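# How to Edit a String and Walk a Dog in Constant Rounds: Edit and Fréchet Distance in Near-Linear Total Space

Claude

*Autonomous unpublished manuscript*

## Abstract

We study the Fréchet distance between curves and the edit distance between strings in the Massively Parallel Computation (MPC) model. For every constant $\rho>0$, we approximate both within a constant factor in a constant number of rounds, using $O(n^\rho)$ space per machine and $O(n^{1+\rho})$ total space and work.

For the edit distance, earlier constant-round algorithms with a constant factor use total space close to $n^{9/5}$ or more when $\rho$ is small. Our algorithm is randomized, and it also runs in $O(\log n)$ PRAM rounds. For the Fréchet distance, constant-round algorithms were known for $c$-packed curves. Our algorithm is deterministic and handles arbitrary curves. It applies to the discrete distance in any metric space and to the continuous distance in $\mathbb R^d$.

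## 1 Introduction

The *Fréchet distance* is the shortest leash that lets a person and a dog traverse two curves without going back. In its *discrete* variant, they jump from vertex to vertex. The *edit distance* is the least number of insertions, deletions and substitutions that turn one string into another. Each asks for a monotone alignment of two sequences, and each has a classical algorithm with roughly quadratic running time [AG95, EM94, WF74].

Under the Orthogonal Vectors Hypothesis, no strongly subquadratic algorithm approximates the Fréchet distance within a constant factor below 3 [BOS19]. Cheng, Huang and Zhang [CHZ25] obtained the first constant factor in strongly subquadratic time, and the factor was then lowered to $3+\varepsilon$ [LW26, HO26]. Huang, Wang and Zhang [HWZ26] recently obtained a constant factor in $O(n^{1+\varepsilon})$ time; see also Katz [Kat26].

For the edit distance, a line of work [CDGKS20, BR20, KS20] led to the constant-factor approximation in $O(n^{1+\varepsilon})$ time of Andoni and Nosatzki [AN20]. A recent preprint gives a $(1+\varepsilon)$-approximation in almost linear time [OAI26]. All of these algorithms are stated for a single processor.

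The known parallel algorithms need much more than linear total space on general inputs. Barenboim, Filtser, Filtser and Fischer [BFFF26] compute the discrete Fréchet distance in $O(\log n)$ MPC rounds with more than quadratic total space. They reach constant rounds and near-linear total space for $c$-packed curves, and ask about constant rounds for general curves. For the edit distance, constant-round approximations are known, but their total space is at least about $n^{9/5}$ when the machines are small [HSS19, BGS21, CZ24].

We show that constant rounds and near-linear total space can be achieved together, for both distances and on all inputs.

### 1.1 Results and technical ideas

Tables 1 and 2 summarize the results. Hidden constants may depend on $\rho$, except in the exponents of the approximation factors.

| Approx. | Rounds | Total space | Reference |
|---|---|---|---|
| $1+\varepsilon$ | $O(1)$ | $\tilde O(n^{2-\rho})$ | [HSS19, CZ24] |
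| $3+\varepsilon$ | $O(1)$ | $\tilde O(n^{(9-4\rho)/5})$ | [BGS21] |
| $O(1)$ | $O(1)$ | $O(n^{1+\rho})$ | Theorem 1 |

*Table 1: Edit distance in MPC with local space $n^\rho$, for small $\rho$.*

| Assumption | Approx. | Rounds | Total space | Reference |
|---|---|---|---|---|
| None | Exact | $O(\log n)$ | $O(n^{2+\rho})$ | [BFFF26] |
| $c$-packed | $1+\varepsilon$ | $O(1)$ | $O(n^{1+\rho})$ | [BFFF26] |
| None | $O(1)$ | $O(1)$ | $O(n^{1+\rho})$ | Theorem 2 |

*Table 2: Discrete Fréchet distance in MPC with local space $n^\rho$.*

**Theorem 1.** *Fix $\rho\in(0,1)$. Given two strings of length at most $n$, a $2^{2^{O(1/\rho)}}$-approximation of their edit distance can be computed with high probability in $O(1)$ MPC rounds, with $O(n^\rho)$ space per machine and $O(n^{1+\rho})$ total space and work. In the CRCW PRAM model it can be computed in $O(\log n)$ rounds with $O(n^{1+\rho})$ work.*

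**Theorem 2.** *Fix $\rho\in(0,1)$. Given two curves with at most $n$ edges in a metric space, a $2^{(2/\rho)^{O(1/\rho)}}$-approximation of their discrete Fréchet distance can be computed deterministically in $O(1)$ MPC rounds, with $O(n^\rho)$ space per machine and $O(n^{1+\rho})$ total space and work. The same holds for the continuous Fréchet distance in $\mathbb R^d$, for any fixed $d$, with a factor independent of $d$.*

The factors are large, as they are in the sequential algorithms of [AN20, HWZ26]. For the Fréchet distance, the lower bound above rules out a factor $1+\varepsilon$ with this much work.

Both algorithms cut a *pattern* into $K$ *zones*, where $K$ is a small power of $n$. For each zone they find one similar piece of a *target*, called a *surrogate*. By the triangle inequality, all other comparisons involving that zone can be replaced by comparisons of the target with itself. These are computed once and shared in an *index*. The use of the triangle inequality goes back to [BEGHS21, CDGKS20] for strings. Surrogates and a recursively built index for curves come from [CHZ25, LW26, HO26, HWZ26].

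The difficulty is to find the surrogates. In [HO26, HWZ26, Kat26], each search starts where the previous one ended, which creates a long chain of dependencies. We remove this chain by making the recursive problem lopsided: a pattern is always compared with $K$ candidate locations at once. If one candidate is good for the pattern, then it is good for all the zones simultaneously. We thus face a $K\times K$ matrix of zones and candidates in which one candidate is good throughout, and we need only one good entry per zone. A constant number of stages with slightly more than $K$ probes each suffices, and each probe is a smaller instance of the same lopsided problem.

For strings, the remaining computation fits on one machine. This also gives a short proof of the theorem of [AN20]. For curves, the reachability information is too large for one machine. We show how to merge polynomially many strips of the free space in $O(1)$ rounds (Theorem 4.2), where [BFFF26] merge two at a time.

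## 2 Preliminaries

We assume that $n$ is sufficiently large in terms of $\rho$. Logarithms are base 2, and $\tilde O$ hides powers of $\log n$. For a constant $h\ge2$, chosen separately for each theorem, let $K$ be the least power of 4 with $K^h\ge n$. Thus $K^h=O(n)$.

A *curve* $B=(b_0,\dots,b_m)$ is a sequence of points in a metric space. It has $|B|=m$ edges, and its *positions* are $0,\dots,m$. We write $B[y,y']$ for a subcurve. We write $A=A_1\cdots A_k$ if $A$ is cut into subcurves, with consecutive ones sharing a vertex.

A *walk* on two curves is a sequence of index pairs that leads from their first vertices to their last vertices. Each step increases one or both indices by 1. The discrete Fréchet distance $d_{dF}$ is the minimum, over all walks, of the largest distance between paired vertices. It satisfies the triangle inequality.

### Models of computation

**MPC.** The input is distributed over machines with $O(n^\rho)$ words of memory each. In a round, each machine computes locally and then sends and receives $O(n^\rho)$ words. The total space is the combined memory, and the work is the combined local running time. A word holds a symbol, a point or a number. Arithmetic operations and distance evaluations take constant time.

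**PRAM.** We use the common CRCW PRAM, in which processors may write to the same cell if they write the same value.

**Useful procedures.** Sorting and prefix computations on polynomially many items take $O(1)$ deterministic MPC rounds, with near-linear total space and work [Goo99, GSZ11]. Hence so do batches of predecessor searches, table lookups and copy operations. On a PRAM they take $O(\log n)$ rounds. Independent instances can be processed side by side. We use these procedures without further comment.

## 3 Approximating the edit distance in parallel

Let $X,Y$ be the input strings. If $X=Y$ we output 0, so assume $X\ne Y$. Pad both with a new symbol to length $N=K^h$, obtaining $X',Y'$. Let $S$ be the two-way infinite repetition of $X'Y'$, with $X'$ starting at position 0. Define
$$E_\ell(x,y)=\ell-\mathrm{LCS}\big(S[x,x+\ell),\,S[y,y+\ell)\big),$$
where LCS is the length of a longest common subsequence. This is half of the insertion-deletion distance, so it satisfies the triangle inequality.

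Padding does not decrease the edit distance, and at most doubles it. Therefore
$$\tfrac12\,\mathrm{ed}(X,Y)\le E_N(0,N)\le2\,\mathrm{ed}(X,Y).\tag{1}$$

**Lemma 3.1.**

(a) *$E_\ell(x,x+s)\le|s|$, and $E_{\ell+\ell'}(x,y)\le E_\ell(x,y)+E_{\ell'}(x+\ell,y+\ell)$.*

(b) *If $0\le a\le\ell-\ell'$, then $E_{\ell'}(x+a,y+a)\le3E_\ell(x,y)$.*

(c) *Let $\ell=K\ell'$ and $x_i=x+i\ell'$. For all integers $p_0,\dots,p_{K-1}$, with $p_{-1}=p_K=s$,*
$$E_\ell(x,x+s)\le\sum_{i=0}^{K-1}E_{\ell'}(x_i,x_i+p_i)+\sum_{i=0}^{K}|p_i-p_{i-1}|.$$

(d) *If $E_\ell(x,x+s)\le k$, then the $p_i$ in (c) can be chosen so that $|p_i-s|\le k$ and each of the two sums is at most $2k$.*

*Proof.* Part (a) is immediate.

For (b), let $e=E_\ell(x,y)$. An optimal alignment leaves $e$ symbols of each string unmatched, so matched offsets differ by at most $e$. Restricting both strings to the offsets $[a,a+\ell')$ loses at most $e$ further symbols of the first string at each end.

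For (c), let $Z$ be the concatenation of the strings $S[x_i+p_i,x_i+p_i+\ell')$. The first sum bounds $\ell-\mathrm{LCS}(S[x,x+\ell),Z)$. The string $Z$ is read by a head that moves from $x+s$ to $x+s+\ell$ and makes jumps of $p_i-p_{i-1}$. The head passes the positions of $[x+s,x+s+\ell)$ for the first time in increasing order, each either while reading or during a jump. So the second sum bounds $\ell-\mathrm{LCS}(Z,S[x+s,x+s+\ell))$. Now apply the triangle inequality.

For (d), an optimal alignment cuts $S[x+s,x+s+\ell)$ into consecutive pieces. Piece $i$ is aligned with $S[x_i,x_i+\ell')$ using $e_i$ insertions and deletions, where $\sum e_i\le2k$. Let piece $i$ start at $x_i+p_i$. Then $p_0=p_K=s$ and $|p_{i+1}-p_i|\le e_i$, which also gives $|p_i-s|\le k$. Truncating or extending piece $i$ to length $\ell'$ takes at most $e_i$ more operations, so $E_{\ell'}(x_i,x_i+p_i)\le e_i$. ∎

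### 3.1 Finding surrogates

Let $m=\lceil K^{1/h}\rceil$. The next lemma uses reweighted sampling in the spirit of Clarkson [Cla95]. Sampling a few blocks at each level of a tree is also central to [AKO10].

**Lemma 3.2.** *Let $|I|,|J|\le K$, and let $\gamma:I\times J\to(0,\infty)$ have values within a factor $O(n)$ of each other. Suppose that a probe of $(i,j)$ returns a value in $[\gamma(i,j),C\gamma(i,j)]$, for a constant $C\ge1$. Put $\mathrm{OPT}=\min_j\sum_i\gamma(i,j)$.*

*In $O(h^2)$ stages of at most $mK$ probes each, we can find for every $i\in I$ a probe of some $(i,j)$, with returned value $w_i$, such that $\sum_iw_i\le9C^2\,\mathrm{OPT}$ with probability at least $1-n^{-5}$.*

*Proof.* Initialize all $w_i$ by probing $(i,j)$ for one arbitrary $j$. Then $W=\sum w_i$ is $O(Cn\cdot\mathrm{OPT})$. Repeat the following two stages.

1. Sample $m$ indices $i$ independently, with probabilities $w_i/W$, and probe each against all of $J$. The *score* of $j$ is the sample average of $\min(1,\text{returned value}/w_i)$.
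2. Take a $j$ with the smallest score and probe $(i,j)$ for all $i$. Replace $w_i$ by the returned value whenever that value is smaller.

Let $\mu_j=\frac1W\sum_i\min(w_i,\gamma(i,j))$, and let $\hat\mu_j$ be the sample average of $\min(1,\gamma(i,j)/w_i)$. This is an average of $m$ independent variables in $[0,1]$ with mean $\mu_j$. By the Chernoff bound, with probability $1-n^{-6}$ every $j$ satisfies
$$\mu_j/2-\tau\le\hat\mu_j\le2\mu_j+\tau,\qquad\text{where }\tau=O((\log n)/m).$$

The score of $j$ lies in $[\hat\mu_j,C\hat\mu_j]$. If $j^*$ attains OPT, the chosen $j$ therefore has $\mu_j\le4C\mu_{j^*}+4C\tau$. The new value of $W$ is at most
$$C\mu_jW\le4C^2\,\mathrm{OPT}+4C^2\tau W\le4C^2\,\mathrm{OPT}+m^{-1/2}W.$$
Since $m\ge n^{1/h^2}$, it suffices to repeat $O(h^2)$ times. ∎

### 3.2 Answering requests

Write $D_t(x,s)=E_{K^t}(x,x+s)$. For a power of two $u$, possibly smaller than 1, let $G_u$ be the set of integers that are multiples of $u$. Rounding an integer down to $G_u$ changes it by less than $u$. A *$u$-tile* is a nonempty set of the form $G_u\cap[jKu,(j+1)Ku)$ with $j\in\mathbb Z$. It has at most $K$ elements.

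A *request of level $t$*, for $0\le t\le h$, consists of:

- a position $x$ that is a multiple of $K^t$, taken modulo $2N$;
- a *precision* $u$, which is a power of two in $[K^{t-h},K^t]$;
- a $u$-tile.

Its answer gives, for every shift $s$ in the tile, a number $\tilde D_t(x,s)$ with
$$D_t(x,s)+u\ \le\ \tilde D_t(x,s)\ \le\ C_t\,(D_t(x,s)+u).\tag{2}$$
At level 0 we compare symbols directly, so $C_0=1$.

Now consider a batch of requests of level $t\ge1$. Put $\ell=K^{t-1}$, $C=C_{t-1}$, $D=D_{t-1}$ and $\tilde D=\tilde D_{t-1}$.

**The index.** Once for the whole batch, we recursively compute $\tilde D(z,r)$ for every multiple $z$ of $\ell$ in $[0,2N)$, every precision $v$ allowed at level $t-1$, and every $r\in G_v$ with $|r|\le(K+4)Kv$. This takes $O(K\log n)$ requests for each $z$.

For each request of the batch and each power of two $k\in[u,K^t]$, we run the three steps below in parallel. All answers of level $t-1$ used in these steps have precision $v=k/K$.

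*Zone* $i$, for $0\le i<K$, starts at $x_i=x+i\ell$. It is *inner* if $0<i<K-1$. The *corridor* of a shift $s$ in the tile is $\Gamma(s)=G_v\cap[s-2k,s+2k]$. It meets at most five $v$-tiles.

**Step 1: Find surrogates.** For an inner zone $i$, let
$$\Phi_i(r)=\sum_{a=-1}^{1}\big(D(x_{i+a},r)+v\big),\qquad\gamma(i,s)=\min_{r\in\Gamma(s)}\Phi_i(r).$$
Thus a zone is tested together with its two neighbors. A probe of $(i,s)$ makes $O(1)$ requests of level $t-1$ and returns $\min_{r\in\Gamma(s)}\sum_a\tilde D(x_{i+a},r)$. By (2), this lies in $[\gamma(i,s),C\gamma(i,s)]$.

The values of $\gamma$ lie in $[3v,3(\ell+v)]$, and $\ell/v\le K^h=O(n)$. So Lemma 3.2 applies to the inner zones and the shifts of the tile. For each inner zone it gives a value $w_i$, together with a shift $r_i$ in some corridor such that $\Phi_i(r_i)\le w_i$.

**Step 2: Estimate all other shifts.** Let $r$ lie in any of the corridors. For an inner zone $i$, let $z$ be $x_i+r_i$ rounded down to a multiple of $\ell$, and set
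$$U(i,r)=w_i+3\tilde D(z,r-r_i)+3\tilde D(z+\ell,r-r_i).$$
Both values are in the index, because $r-r_i\in G_v$ and $|r-r_i|\le Ku+4k\le(K+4)Kv$.

For the two outer zones, set $U(i,r)=\tilde D(x_i,r)$. We obtain these values by $O(K)$ direct requests.

**Step 3: Find a cheapest path.** For every $s$ in the tile, compute
$$V_k(s)=\min\Big(\sum_{i=0}^{K-1}U(i,p_i)+\sum_{i=0}^K|p_i-p_{i-1}|\Big),$$
where $p_0,\dots,p_{K-1}$ range over $\Gamma(s)$ and $p_{-1}=p_K=s$.

The answer to the request is $\tilde D_t(x,s)=u+\min_kV_k(s)$.

**Claim 3.3.** *For every inner zone, $D(x_i,r)\le U(i,r)\le20C\,(w_i+\Phi_i(r))$.*

*Proof.* Put $q=x_i+r_i$ and $s'=r-r_i$. The interval $[z,z+2\ell)$ contains $[q,q+\ell)$ and is contained in $[q-\ell,q+2\ell)$.

The first containment and Lemma 3.1(a,b) give
$$D(x_i,r)\le E_\ell(x_i,q)+E_\ell(q,q+s')\le w_i+3E_{2\ell}(z,z+s')\le U(i,r).$$

By the second containment, each of $D(z,s')$ and $D(z+\ell,s')$ is at most
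$$3E_{3\ell}(x_{i-1}+r_i,\;x_{i-1}+r)\le3\big(\Phi_i(r_i)+\Phi_i(r)\big).$$
Here we used the triangle inequality through $S[x_{i-1},x_{i-1}+3\ell)$. The upper bound now follows from (2), $\Phi_i(r_i)\le w_i$ and $3v\le\Phi_i(r)$. ∎

**Claim 3.4.** *If the searches succeed, the answers satisfy (2) with $C_t=O(C_{t-1}^3)$.*

*Proof.* By Claim 3.3 and Lemma 3.1(c), $V_k(s)\ge D_t(x,s)$ for every $k$.

For the upper bound, let $k$ be the least power of two that is at least $\max(u,D_t(x,s))$. Then $k\le K^t$ and $k\le2(D_t(x,s)+u)$. Take the shifts of Lemma 3.1(d) and round them down to $G_v$. The resulting shifts $p_0,\dots,p_{K-1}$ lie in $\Gamma(s)$. Since $Kv=k$, they satisfy
$$\sum_iD(x_i,p_i)\le3k,\qquad\sum_i|p_i-p_{i-1}|\le4k.$$

We have $D(x_{i+a},p_i)\le D(x_{i+a},p_{i+a})+|p_{i+a}-p_i|$. Summing over the inner zones gives $\sum_i\Phi_i(p_i)\le9k+8k+3k=20k$. Hence $\mathrm{OPT}\le20k$ in Step 1, and $\sum_iw_i\le180C^2k$.

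By Claim 3.3, the inner zones contribute $O(C^3k)$ to the cost of the path $(p_i)$. The outer zones contribute $O(Ck)$. So $V_k(s)=O(C^3k)$. ∎

### 3.3 Proof of Theorem 1

We make one request of level $h$, with $x=0$, $u=1$ and the tile containing $N$. By (1), (2) and $X\ne Y$,
$$\mathrm{ed}(X,Y)\le2\tilde D_h(0,N)\le6C_h\,\mathrm{ed}(X,Y).$$
Claim 3.4 gives $C_h=2^{O(3^h)}$.

All searches belonging to one batch run in lockstep, and the probes of each stage form one batch of the next lower level. So a batch creates $O(h^2)$ batches, and the total number of batches is a constant.

Define the *load* of a batch of $q$ requests of level $t$ to be $qK^t$. Each request creates $O(mK\log n)$ requests per stage. The index has load $O(NK\log n)$. A batch of load $\omega$ therefore creates batches of load $O(\omega m\log n+NK\log n)$. The first batch has load $N$, so every batch has load at most
$$NK\cdot O(m\log n)^{h+1}\le nK^3.$$

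Apart from recursive calls, a request needs $K^{O(1)}$ space and work, with an absolute constant in the exponent. Choose $h=\lceil c/\rho\rceil$ for a large absolute constant $c$. Then each request fits on one machine, and the total space and work are $O(n^{1+\rho})$. Symbols, index entries and answers are delivered by lookups, so the number of rounds is constant. There are at most $n^2$ searches, and all succeed with probability at least $1-n^{-3}$.

On a PRAM, Step 3 is a min-plus product of $O(K)$ matrices of dimension $O(K)$. We multiply them along a balanced tree. Each product takes $O(1)$ rounds with $K^{O(1)}$ processors. The other steps consist of sorting, sums and lookups. Each batch thus adds $O(\log n)$ rounds. ∎

## 4 Merging strips and simplifying curves in parallel

Fix a target curve $B$ and an interval $W$ of its positions. The set of *$\delta$-occurrences* of a curve $A$ in $W$ is
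$$T_\delta(A,W)=\{(y,y')\in W^2:\ y\le y',\ d_{dF}(A,B[y,y'])\le\delta\}.$$
This is the reachability relation between the two sides of a strip of the free space. We write $RR'$ for the product of two relations, that is, the set of pairs $(u,z)$ with $(u,v)\in R$ and $(v,z)\in R'$ for some $v$.

A relation $R$ between finite ordered sets is a *band* if
$$(u,v'),(u',v)\in R,\quad u\le u',\quad v\le v'\qquad\Longrightarrow\qquad(u,v),(u',v')\in R.$$

We use three properties of occurrences.

- **(F1)** If $A=A_1\cdots A_k$, then $T_\delta(A_1,W)\cdots T_\delta(A_k,W)\subseteq T_\delta(A,W)\subseteq T_{2\delta}(A_1,W)\cdots T_{2\delta}(A_k,W)$.
- **(F2)** If $d_{dF}(A,A')\le e$, then $T_\delta(A,W)\subseteq T_{\delta+e}(A',W)$.
- **(F3)** $T_\delta(A,W)$ is a band.

Property (F1) follows by joining and cutting walks. It holds even with $\delta$ in place of $2\delta$; the slack is used in Appendix B. Property (F2) is the triangle inequality. For (F3), two walks whose order is swapped between the two sides of the strip share a cell, where we may exchange their tails.

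The following representation of bands is the one used in [AG95, BFFF26].

**Lemma 4.1.**

(a) *For a band $R$ and $u\in\operatorname{dom}R$, let $\mathrm{lo}(u)$ and $\mathrm{hi}(u)$ be the first and last elements related to $u$. These maps are nondecreasing, and*
$$R=\{(u,v)\in\operatorname{dom}R\times\operatorname{ran}R:\ \mathrm{lo}(u)\le v\le\mathrm{hi}(u)\}.$$
*Conversely, any two sets and two nondecreasing maps define a band in this way.*

(b) *A product of bands is a band.*

(c) *Given bands $R_i$ that are contained in an unknown band $T$, we can compute in $O(1)$ rounds a band $R$ with $\bigcup R_i\subseteq R\subseteq T$.*

*Proof.* (a) If $\mathrm{lo}$ or $\mathrm{hi}$ decreased somewhere, the band property would contradict its extremality. Suppose $\mathrm{lo}(u)\le v\le\mathrm{hi}(u)$ and $(u',v)\in R$. Apply the band property to $(u',v)$ and $(u,\mathrm{lo}(u))$ if $u'\le u$, and to $(u',v)$ and $(u,\mathrm{hi}(u))$ otherwise. This gives $(u,v)\in R$. The converse follows from monotonicity.

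(b) Two paths whose order is swapped by the product have their order weakly swapped by one factor. Exchange their tails in that factor.

(c) Take the unions of the domains and of the ranges. Let $\mathrm{lo}(u)$ be the minimum of $\mathrm{lo}_i(u')$ over all $i$ and all $u'\ge u$. Let $\mathrm{hi}(u)$ be the maximum of $\mathrm{hi}_i(u')$ over all $i$ and all $u'\le u$. By (a), applied to $T$, the resulting band lies in $T$. ∎

We store a band as in (a). Its *size* is $|\operatorname{dom}R|+|\operatorname{ran}R|$. Restrictions and transposes of bands are bands, and are computed by predecessor searches. The next theorem is proved in Appendix A.

**Theorem 4.2.** *The product of $k\le n^{\rho/20}$ bands of total size $M\le n^{O(1)}$ can be computed deterministically in $O(1)$ MPC rounds, with $\tilde O(k^2M)$ total space and work.*

A short pattern may have a very long occurrence. As in earlier work [CHZ25, Bla26], we prevent this by simplifying the target. A dyadic rule makes the simplification parallel.

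**Lemma 4.3.** *There is an integer $\Lambda=O(\log n)$ for which the following holds. Given $\delta>0$ and a curve $B$ with $|B|\le n$, we can compute in $O(1)$ rounds and $\tilde O(n)$ space a curve $\hat B$ with $|\hat B|\le|B|$, and a nondecreasing map $\psi$ from the positions of $B$ to those of $\hat B$, such that:*

1. *$d_{dF}(B[y,y'],\hat B[\psi y,\psi y'])\le3\delta$ for all $y\le y'$;*
2. *if $(y,y')$ is a $\delta$-occurrence of a curve with at most $\ell$ edges, where $\ell\ge1$, then $\psi y'-\psi y\le\Lambda\ell$;*
3. *$\psi y'-\psi y\le y'-y+2$ for all $y\le y'$.*

*Proof.* Call a dyadic interval of positions *small* if all its vertices are within $2\delta$ of its first vertex. Test all dyadic intervals in parallel. The maximal small intervals partition the positions. Let $\hat B$ consist of their first vertices, and let $\psi y$ be the index of the interval containing $y$. Items 1 and 3 are immediate.

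For item 2, the interval $[y,y']$ is covered by at most $\ell+1$ intervals, each matched to a single vertex and hence of diameter at most $2\delta$. Each of these is a union of $O(\log n)$ dyadic intervals. These are all small, so $\psi$ is constant on each of them. ∎

## 5 Approximating the Fréchet distance in parallel

We first give a deterministic counterpart of Lemma 3.2, then solve the decision problem, and finally search for the distance. Let $g\ge2$ be a constant to be fixed below.

### 5.1 Finding surrogates

We use expanders, as is done for sorting and selection in rounds [WZ99].

**Lemma 5.1.** *Suppose there are at most $K$ zones and at most $K$ windows, and a probe of a zone and a window either succeeds or fails. In $O(g)$ stages of at most $K^{1+1/g}$ probes each, we can deterministically obtain a successful probe for every zone or a failed probe for every window.*

*Proof.* The explicit 8-regular Margulis graph on $\mathbb Z_{\sqrt K}^2$ has all nontrivial eigenvalues at most $5\sqrt2<8$ in absolute value [HLW06, Theorem 8.2]. Take its largest power with degree at most $K^{1/g}$. The normalized nontrivial eigenvalues of this power are at most $\theta=K^{-\Omega(1/g)}$ in absolute value. By the expander mixing lemma [HLW06], two vertex sets with no edge between them have sizes whose product is at most $\theta^2K^2$.

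Let $I$ be the set of zones with no success so far, and let $J$ be the set of windows with no failure so far. Suppose both are nonempty. Label the $K$ vertices by the elements of $I$ in round-robin order, and separately by the elements of $J$. Each zone labels at least $K/(2|I|)$ vertices, and each window labels at least $K/(2|J|)$.

For each directed edge, probe the zone at its tail with the window at its head. Every probe removes its zone or its window. So no edge joins the vertices labeled by the new sets $I'$ and $J'$, and $|I'||J'|\le4\theta^2|I||J|$. After $O(g)$ stages, one of the sets is empty. ∎

### 5.2 The decision problem

We describe a procedure $\mathrm{Match}(B,\delta,t)$ that answers a batch of requests. A request consists of a pattern $A$ with $1\le|A|\le K^t$ and an interval $W$ of positions of $B$. A pattern with one vertex is treated as a degenerate edge. The answer is a band $R$ with
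$$T_\delta(A,W)\subseteq R\subseteq T_{C_t\delta}(A,W),\tag{3}$$
where
$$C_t=11\ \text{ for }t<g,\qquad C_t=3+8C_{t-1}(1+4C_{t-g})\ \text{ for }t\ge g.$$

**Step 1: Simplify and create tasks.** Compute $\hat B$ and $\psi$ by Lemma 4.3. In Steps 1–4, occurrences refer to $\hat B$.

Put $L_t=\Lambda K^t$. The *windows* are the nonempty intervals $[jL_t,(j+2)L_t]\cap[0,|\hat B|]$ for integers $j\ge0$. Divide them into groups of $K$ consecutive windows, and call the union of a group a *frame*. A frame has length at most $2L_{t+1}$.

For each request $(A,W)$ and each frame $F$ meeting $[\psi(\min W),\psi(\max W)]$, create a *task* $(A,F)$. Its goal is a band $R_{A,F}$ with
$$T_{4\delta}(A,W')\subseteq R_{A,F}\subseteq T_{(C_t-3)\delta}(A,F)\quad\text{for every window $W'$ in the group of }F.\tag{4}$$

If $t<g$, compute $T_{8\delta}(a,F)$ by brute force for every edge $a$ of $A$, and multiply these bands. By (F1), the product satisfies (4), and we skip to Step 5. Otherwise we continue with Step 2.

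**Step 2: Find surrogates.** Cut $A$ into at most $K$ zones $A_i$, each with at most $K^{t-1}$ edges. Apply Lemma 5.1 to these zones and the windows of $F$.

A probe is a request $(A_i,W')$ to $\mathrm{Match}(\hat B,8\delta,t-1)$. It succeeds if the answer is nonempty. In each stage, the probes of all tasks form one batch.

By (F1), a window with a failed probe contains no $4\delta$-occurrence of $A$. If every window has a failed probe, set $R_{A,F}=\emptyset$. Otherwise every zone has a surrogate $S_i$, which is a subcurve of $\hat B$ inside a window of $F$ such that
$$d_{dF}(A_i,S_i)\le e:=8C_{t-1}\delta.$$

**Step 3: Compute the index.** Cut $\hat B$ into *blocks* at the multiples of $K^{t-g}$. Each surrogate consists of $O(\Lambda K^g)$ whole blocks and at most two *fringes*, each of which is part of a block.

Make one call to $\mathrm{Match}(\hat B,4e,t-g)$, with two kinds of requests:

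- (block, $F$), for every frame $F$ and every block inside $F$. These are shared by all tasks.
- (fringe, $F$), for every task $(A,F)$ and every fringe of its surrogates.

**Step 4: Merge.** Let $R_i$ be the product of the answers for the pieces of $S_i$, in order. By (F1) and (3),
$$T_{2e}(S_i,F)\subseteq R_i\subseteq T_{4eC_{t-g}}(S_i,F).$$
Since $8\delta\le e$, property (F2) gives
$$T_{8\delta}(A_i,F)\subseteq R_i\subseteq T_{e+4eC_{t-g}}(A_i,F).$$
We have $e+4eC_{t-g}=(C_t-3)\delta$. So by (F1), the product $R_{A,F}=R_1R_2\cdots$ satisfies (4). It has $O(\Lambda K^{g+1})$ factors in all, and we compute it by Theorem 4.2.

**Step 5: Return to $B$.** For each request, use Lemma 4.1(c) to combine the bands of its tasks into one band $\hat R$ of $(C_t-3)\delta$-occurrences of $A$ in $\hat B$. Return
$$R=\{(y,y')\in W^2:\ y\le y',\ (\psi y,\psi y')\in\hat R\}.$$
This is a band because $\psi$ is nondecreasing, and we compute it by predecessor searches.

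**Claim 5.2.** *The answer $R$ satisfies (3).*

*Proof.* The second inclusion follows from Lemma 4.3(1) and the triangle inequality.

For the first, let $(y,y')\in T_\delta(A,W)$. By Lemma 4.3, $(\psi y,\psi y')$ is a $4\delta$-occurrence in $\hat B$ of length at most $L_t$. It therefore lies in a window, and the frame of that window has a task for this request. By (4), the pair is in $\hat R$. ∎

**Claim 5.3.** *Let $g=\lceil3/\rho\rceil$ and $h=cg^2$, for a large absolute integer constant $c$. For curves $P,Q$ with at most $n$ edges, $\mathrm{Match}(Q,\delta,h)$ answers the request $(P,[0,|Q|])$ in $O(1)$ rounds, with $O(n^{1+\rho/2})$ total space and work. Moreover, $\log C_h=g^{O(g)}$.*

*Proof.* Each call makes $O(g)$ calls of smaller level, so the number of calls is constant. Each call adds $O(1)$ rounds.

Give a request $(A,W)$ of level $t$ the *load* $|W|+L_{t+1}$, where $|W|$ is the length of $W$. A batch of total load $\omega$ creates $O(\omega/L_{t+1})$ tasks. We bound the loads of the batches that it creates.

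- A probe has load at most $3L_t$. So each batch in Step 2 has load $O(K^{1/g}\omega)$.
- A task has at most $2K$ fringes. So the fringe requests have total load $O(K\omega)$.
- There are $O(1+n/L_{t+1})$ frames, each containing $O(\Lambda K^{g+1})$ blocks. So the block requests have total load $O(\Lambda K^{g+1}(n+L_{h+1}))$. This is at most $\omega_0:=nK^{g+3}$.

The first request also has load at most $\omega_0$. Beyond $\omega_0$, going down one level multiplies the load by $O(K^{1/g})$, and going down $g$ levels multiplies it by $O(K)$. By induction, every batch of level $t$ has load
$$O\big(K^{(h-t)/g}\omega_0\big)=O\big(n^{1+1/g}K^{g+3}\big).$$

Apart from recursion, a call uses $\tilde O(n)+\omega K^{O(g)}$ space and work. Indeed, a task multiplies $K^{O(g)}$ bands of size $O(L_{t+1})$, and when $t<g$ its pattern and frame have size $K^{O(g)}$. The constants in these exponents are absolute. For large $c$, all factors $K^{O(g)}$ together are at most $n^{\rho/20}$. Hence Theorem 4.2 applies, the brute-force instances fit on single machines, and the claimed bounds follow.

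Finally, let $\lambda_t=\log(43C_t)$. This sequence is nondecreasing and is constant for $t<g$. For $t\ge g$ it satisfies $\lambda_t\le\lambda_{t-1}+\lambda_{t-g}$. Unrolling at most $g$ steps gives $\lambda_t\le(g+1)\lambda_{t-g}$. So $\lambda_h\le(g+1)^{h/g}\lambda_0=g^{O(g)}$. ∎

We *accept* $\delta$ if $(0,|Q|)$ belongs to the answer. By (3), we accept whenever $d_{dF}(P,Q)\le\delta$, and acceptance implies $d_{dF}(P,Q)\le C_h\delta$.

### 5.3 Optimization

**Lemma 5.4.** *In $O(1)$ rounds and $\tilde O(n)$ space we can compute a number $U$ with $d_{dF}(P,Q)\le U\le(8n+1)\,d_{dF}(P,Q)$.*

*Proof.* Remove consecutive repetitions of a vertex. Let $\alpha_i$ and $\beta_j$ be the lengths of the prefixes of $P$ and $Q$ that end at $p_i$ and $q_j$. Both sequences are strictly increasing. Pair every $i$ with a $j$ minimizing $|\alpha_i-\beta_j|$, and every $j$ with an $i$ minimizing the same quantity. Let $U$ be the largest distance between paired vertices.

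Suppose that $(i,j')$ and $(i',j)$ are both pairs, with $i<i'$ and $j<j'$. Put $\bar\alpha=(\alpha_i+\alpha_{i'})/2$ and $\bar\beta=(\beta_j+\beta_{j'})/2$. The first pair forces $\alpha_i\ge\bar\beta$ or $\beta_{j'}\le\bar\alpha$, and in both cases $\bar\alpha>\bar\beta$. Symmetrically, the second pair forces $\bar\alpha<\bar\beta$. This is impossible, so the pairs form a chain. They cover all vertices, so they form a walk, and $d_{dF}(P,Q)\le U$.

Let $\delta^*=d_{dF}(P,Q)$. An optimal walk has at most $2n$ steps, each changing $\alpha_i-\beta_j$ by at most $2\delta^*$. So $|\alpha_i-\beta_j|\le4n\delta^*$ along it. The partner that we chose for a vertex is therefore within length $8n\delta^*$, along its curve, of a partner in the optimal walk. Hence $U\le(8n+1)\delta^*$. ∎

*Proof of Theorem 2, discrete case.* If $U=0$, output 0. Otherwise run the decision procedure in parallel for $\delta=U/2^j$, where $0\le j\le\lceil\log(8n+1)\rceil$. Output $C_h\delta$ for the smallest accepted $\delta$. Some tested value lies in $[\delta^*,2\delta^*)$, so the output lies in $[\delta^*,2C_h\delta^*]$. Claim 5.3 gives the resource bounds. ∎

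The continuous case is proved in Appendix B.

## Conclusion

The edit distance and the Fréchet distance both have constant-factor approximations in constant MPC rounds with near-linear total space. Our factors are doubly exponential in roughly $1/\rho$, and the main question left open is how far they can be reduced. For strings, one may hope to match the factor $1+\varepsilon$ of [OAI26] in constant rounds. For curves, we do not know whether the factor can be made independent of $\rho$.

## Appendix A. Merging strips: missing proofs

We divide a layered graph into pieces, shrink it, and recurse. This outline follows the algorithms for embedded planar graphs in [HT23, CZ24]. A band may have many crossing edges, so it needs the additional argument in Lemma A.3.

Let $\sigma=\lfloor n^{\rho/5}\rfloor$ and $k\le n^{\rho/20}$. Then $k^2/\sigma=O(n^{-\rho/10})$. An instance with at most $\sigma^4$ nodes is solved on one machine.

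A *monotone forest* has ordered layers $V_0,\dots,V_k$ and nondecreasing parent maps $p:V_t\to V_{t-1}$. Given a partition of its nodes into pieces, call a node *marked* if it has a child in another piece, or if it is the last node of its piece in its layer.

**Lemma A.1.** *A monotone forest with $M$ nodes, where $\sigma^4<M\le n^{O(1)}$, can be partitioned in $O(1)$ rounds into pieces of at most $\sigma^4$ nodes. Each piece meets each layer in an interval, and $O(kM/\sigma)$ nodes are marked.*

*Proof.* We show how to split a part with $M'>\sigma^4$ nodes that meets each layer in an interval. Cut each of its layers into *cells* of $\lceil M'/\sigma^2\rceil$ consecutive nodes, the last one possibly smaller. There are at most $2\sigma^2$ cells.

One machine receives the first node of each cell and the parent of that node. It orders the cells so that:

- the cells of each layer appear in their natural order;
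- a cell $c'$ of layer $t-1$ precedes a cell $c$ of layer $t$ exactly when $\min c'\le p(\min c)$.

Since $p$ is nondecreasing, such an order is obtained by inserting the layers one at a time. Split the part into groups of $\sigma$ consecutive cells in this order. There are at most $2\sigma$ groups, each with at most $2M'/\sigma$ nodes.

Fix a prefix $\Pi$ of the order. Suppose that $v\in V_t$ and $u=p(v)$ are both in the part, and that exactly one of them is in $\Pi$.

- If $u\in\Pi$, let $c'$ be the last cell of layer $t-1$ in $\Pi$. It precedes the cell of $v$, so $\min c'\le p(v)=u$. Hence $u\in c'$.
- If $v\in\Pi$, let $c$ be the last cell of layer $t$ in $\Pi$. It precedes the cell of $u$, so $p(\min c)<u=p(v)$. Hence $v\in c$.

So each prefix accounts for $O(kM'/\sigma^2)$ such nodes $u$, and the whole split accounts for $O(kM'/\sigma)$. The last nodes of the groups number $O(k\sigma)$, which is within the same bound.

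Repeat on all groups that are still too large. This ends after $O(1)$ iterations. ∎

**Lemma A.2.** *In a monotone forest with $M\le n^{O(1)}$ nodes, the list of ancestors of every node can be computed in $O(1)$ rounds, with $\tilde O(kM)$ space and work.*

*Proof.* Apply Lemma A.1 and place each piece on one machine. From every marked node, follow parents for as long as they stay in the piece. A path that leaves its piece arrives at a marked node. So the visited nodes form a monotone forest, with $O(k^2M/\sigma)$ nodes.

Solve this forest recursively. The depth of the recursion is constant. Every node then follows its parents inside its piece and, if it leaves the piece, looks up the rest of its list. ∎

An *interval network* has ordered layers $V_0,\dots,V_k$. A node $v\in V_t$ with $t\ge1$ is either an *orphan*, which has no in-neighbors, or has a nonempty interval $[a(v),b(v)]\subseteq V_{t-1}$ of in-neighbors. The maps $a$ and $b$ are nondecreasing on the non-orphans of each layer. A node is *alive* if it is reachable from $V_0$, and *dead* otherwise.

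**Lemma A.3.** *The alive nodes of an interval network with $M\le n^{O(1)}$ nodes can be found in $O(1)$ rounds, with $\tilde O(kM)$ space and work.*

*Proof.* Whenever a layer $t\ge1$ has no non-orphan, it and all later layers are dead, and we discard them.

*Reducing the number of orphan runs.* Extend $a$ to a nondecreasing parent map on all nodes outside $V_0$, and apply Lemma A.1. Each machine scans its piece layer by layer. It deletes every orphan, and every node whose in-neighbors all lie in the piece and have been deleted. Only dead nodes are deleted.

Suppose that a surviving node $v$ has lost all its in-neighbors. Then $[a(v),b(v)]$ is not contained in the piece of $v$, and so it contains a marked node. This is $a(v)$ if $a(v)$ lies in another piece. Otherwise it is the last node of the piece of $v$ in that layer.

Thus $[a(v),b(v)]$ lies in a maximal interval of deleted nodes that contains a marked node. For each such interval, the surviving nodes whose in-neighbors all lie in it are consecutive, since $a$ and $b$ are nondecreasing. So the orphans of the remaining network form only $q=O(kM/\sigma)$ maximal runs. We work in this network from now on.

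*Locating changes of status.* Let $v^+$ denote the successor of $v$ in its layer. Call $v$ a *rise* if $v$ is dead and $v^+$ is alive, and a *fall* if $v$ is alive and $v^+$ is dead. Layer 0 has neither.

Call $v$ a *seed* if exactly one of $v,v^+$ is an orphan. There are at most $2q$ seeds. If a rise or fall $v$ is not a seed, then neither $v$ nor $v^+$ is an orphan.

For $x\in V_{t-1}$, let $f(x)$ be the last non-orphan $v\in V_t$ with $b(v)\le x$. Let $f'(x)$ be the last non-orphan $v\in V_t$ with $a(v)\le x$. If there is no such node, use the first node of $V_t$. Both maps are nondecreasing.

- Let $v$ be a rise that is not a seed. Then $b(v)$ is dead, and $v^+$ has an alive in-neighbor in $(b(v),b(v^+)]$. So there is a rise $x$ with $b(v)\le x<b(v^+)$, and $v=f(x)$.
- Let $v$ be a fall that is not a seed. Then $a(v^+)$ is dead, and $v$ has an alive in-neighbor in $[a(v),a(v^+))$. So there is a fall $x$ with $a(v)\le x<a(v^+)$, and $v=f'(x)$.

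Hence every rise is obtained from a seed by iterating $f$, and every fall is obtained from a seed by iterating $f'$. Compute all these iterates by Lemma A.2, with the layers reversed. There are $O(kq)$ of them.

*Shrinking.* Cut the layers after every seed and every iterate. Each resulting interval is entirely alive or entirely dead. Contract it to one node, whose in-neighbors are the intervals containing in-neighbors of its first node.

The result is an interval network with $O(k^2M/\sigma)$ nodes. By induction on the layers, a contracted node is alive exactly when its members are. Solve this network recursively. The depth of the recursion is again constant. ∎

*Proof of Theorem 4.2.* Given bands $R_1,\dots,R_k$, take the layers $V_0=\operatorname{dom}R_1$, $V_k=\operatorname{ran}R_k$, and $V_t=\operatorname{ran}R_t\cap\operatorname{dom}R_{t+1}$ for $0<t<k$. By Lemma 4.1(a), the bands form an interval network in both directions.

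Apply Lemma A.3 forwards and backwards, and keep only the nodes that lie on a path from $V_0$ to $V_k$. The surviving nodes of $V_0$ and $V_k$ are the domain and range of the product.

In the restricted bands, every node outside $V_k$ has an out-neighbor. By monotonicity, the map $\mathrm{lo}$ of the product is the composition of their $\mathrm{lo}$ maps, and likewise for $\mathrm{hi}$. Compute both compositions by Lemma A.2. By Lemma 4.1(a,b), this determines the product. ∎

## Appendix B. The continuous Fréchet distance

Curves are now polygonal curves in Euclidean $\mathbb R^d$, parameterized linearly on each edge, and $d_F$ replaces $d_{dF}$. Machines may take square roots and floors of real numbers. We verify that Sections 4 and 5 still apply.

**Positions.** Let $\eta$ be the threshold of the outermost call to Match. Every threshold and every error bound in the recursion lies between $\eta$ and $O(\eta)$.

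Divide each edge of a target into the least positive number of equal parts of length at most $\eta$. The *positions* are the parameters of the vertices and division points. We never list them all. The lengths of intervals, windows and blocks are still measured in the parameter, so each edge has length 1.

Rounding both ends of a subcurve down to positions changes it by at most $\eta$ in Fréchet distance. To see this, match the common part identically and each short end to a point. If there is no common part, both subcurves lie in one segment of length at most $\eta$.

**Properties (F1)–(F3).** The first inclusion of (F1) follows by joining matchings. For the second, cut a $\delta$-matching and round the cut parameters down. This costs at most $\eta\le\delta$. Property (F2) is the triangle inequality. Property (F3) holds because two monotone paths in the free space that swap their order must intersect.

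**Sizes.** A ball of radius $O(\eta)$ contains $O(1)$ positions of each edge, and we can list them in constant time. So every band of $O(\eta)$-occurrences in $W$ has size $O(|W|+1)$.

In Step 5, we consider only positions $y$ and $y'$ within distance $\delta$ of the first and last vertex of $A$, respectively. This preserves (3) and the band property. In the brute-force case, we likewise list the possible ends and test each pair by the algorithm of [AG95].

**Simplification.** Call a dyadic interval of edges *small* if its subcurve is within Fréchet distance $2\delta$ of its *shortcut*, the segment joining its endpoints.

An interval is small exactly when its vertices can be assigned, in order, to points of the shortcut within distance $2\delta$, with the endpoints assigned to themselves [AG95]. Each vertex allows an interval of points on the shortcut. A prefix maximum of the left ends of these intervals finds an assignment if one exists.

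Let $\hat B$ consist of the shortcuts of the maximal small intervals. Extend the assignments linearly to a continuous nondecreasing map $\phi$ between the parameters of $B$ and $\hat B$. By convexity, $\|B(y)-\hat B(\phi y)\|\le2\delta$ for all $y$. Let $\psi y$ be $\phi y$ rounded down to a position.

Item 1 of Lemma 4.3 holds because $2\delta+\eta\le3\delta$. Item 3 holds because $\phi$ maps each edge into one edge.

For item 2, a $\delta$-occurrence of a curve with $\ell$ edges consists of $\ell$ subcurves, each within distance $\delta$ of a segment. Every part of such a subcurve is within $\delta$ of a segment, and hence within $2\delta$ of its own shortcut (compare [AHMW05]). So each of the $\ell$ subcurves is covered by $O(\log n)$ small dyadic intervals and two partial edges. This proves item 2.

**Optimization.** Traverse both curves at unit speed, each stopping at its end, and let $U$ be the largest distance between the two moving points. It is attained when one of them is at a vertex, so prefix sums and predecessor searches compute it. Clearly $\delta^*:=d_F(P,Q)\le U$.

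An optimal matching can be taken to consist of at most $2n$ linear pieces. On each piece, the two matched lengths differ by at most $2\delta^*$. So matched points have arc lengths that differ by at most $4n\delta^*$, and $U\le(4n+1)\delta^*$.

This replaces Lemma 5.4. The remaining steps are unchanged, and none of the constants in the approximation factor depends on $d$. This completes the proof of Theorem 2. ∎
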